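\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\Q}{{\sf Q}}
\newcommand{\Z}{{\sf Z}}
\newcommand{\ep}{\varepsilon}

\title{\Large\sf Finite time bubble trees for the five dimensional\\ energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $L\geq1$ we construct a solution of $u_t=\Delta u+|u|^{4/3}u$ in $\R^5\times(0,T)$ which stays bounded in $H^1$, blows up only at the origin, and forms there a bubble tree of depth $L$. The root of the tree is a ground state of scale $(T-t)^2$. Each further generation consists of three ground states which lie in the core of a bubble of the previous generation and have the opposite sign. The scales in generation $g$ are asymptotic to multiples of
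\[
 (T-t)^{a_g},\qquad a_g=\tfrac12(3\cdot5^g+1)=2,\ 8,\ 38,\ \dots
\]
A radial solution bounded in $\dot H^1$ is known to have exactly one bubble at a finite blowup time. Our result shows that this rigidity is lost without radial symmetry.
\end{abstract}

\section{Introduction}
We study finite time singularities of the problem
\begin{equation}\label{eq}
 \begin{cases}
 u_t=\Delta u+|u|^{p-1}u & \text{in } \R^n\times(0,T),\\
 u(x,0)=u_0(x) & \text{on } \R^n.
 \end{cases}
\end{equation}
If $u_0$ is bounded and the life span $T$ is finite, then $\|u(t)\|_\infty\to\infty$ as $t\to T$. The blowup is of type I if $(T-t)^{\frac1{p-1}}\|u(t)\|_\infty$ stays bounded, and of type II otherwise. Below the Sobolev exponent $p_{\rm S}=\frac{n+2}{n-2}$ only type I occurs \cite{GK,GMS}. Above it, radial type II solutions exist when $n\geq11$ and $p$ is large \cite{HV}, and they are ruled out in an intermediate range of $p$ \cite{MM}.

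In the energy critical case $p=p_{\rm S}$, a type II blowup is produced by a concentrating steady state, called a bubble. Filippas, Herrero and Vel\'azquez \cite{FHV} predicted such solutions for $3\leq n\leq6$. They were constructed by Schweyer \cite{Sch} for $n=4$, by del Pino, Musso and Wei \cite{dPMW5} and Harada \cite{Ha5} for $n=5$, by del Pino, Musso, Wei, Zhang and Zhou \cite{dPMWZZ} for $n=3$, and by Harada \cite{Ha6} for $n=6$. In the last work the bubble is squeezed by a second singularity of the opposite sign, an ODE blowup, and the local energy tends to $-\infty$. For $n\geq7$, type II blowup is excluded near the ground state \cite{CMR}, for nonnegative solutions \cite{WW}, and for radial solutions bounded in $\dot H^1$ \cite{KM1}.

Each solution constructed in these works has one bubble at a singular point. The general theory leaves room for much more. By the results of Aryan \cite{Ar1,Ar2}, a solution bounded in $\dot H^1$ decomposes into finitely many bubbles and a remainder. These results do not restrict the number of bubbles, and they allow bubbles to concentrate inside other bubbles. Such a configuration is called a \emph{bubble tree}, and a basic question is whether a finite time singularity can contain one.

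Trees do form in infinite time, for the harmonic map flow \cite{Top} and for \eqref{eq} with $n\geq7$ \cite{dPMWt}. In finite time, the results known to us for these two flows are negative. Van der Hout \cite{Hout} excluded trees for the equivariant harmonic map flow on the disk. Recently T.~Kim \cite{Kim} proved that for $n=3,4,5$ every radial solution of \eqref{eq} with $p=p_{\rm S}$ which is bounded in $\dot H^1$ and blows up in finite time has exactly one bubble. Without symmetry, K.~Kim and Merle \cite{KM2} classified several regimes for $n\geq7$ in which the bubbles converge to distinct points in infinite time. Finite time singularities containing several solitons are known for other equations, such as the mass critical Schr\"odinger equation \cite{MR}, the Keller--Segel system \cite{CGMN} and wave maps \cite{JK}.

We prove that for $n=5$ finite time bubble trees of bounded energy exist, and that their depth can be prescribed. We know of no earlier example of this kind for \eqref{eq}, in any dimension.

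\section{Main result}
From now on $n=5$ and $p=\frac73$. The ground state, rescaled by $\lambda>0$ and moved by $\xi\in\R$ along the first axis, is
\[
 \Q(y)=\Big(1+\frac{|y|^2}{15}\Big)^{-\frac32},\qquad
 \Q_{\lambda,\xi}(x)=\lambda^{-\frac32}\Q\Big(\frac{x-\xi e_1}{\lambda}\Big).
\]
A function of $x=(x_1,x')$ is called \emph{symmetric} if it depends only on $|x_1|$ and $|x'|$. We put
\[
 a_g=\frac{3\cdot5^g+1}{2},\qquad\text{so that}\quad a_0=2,\quad a_g=5a_{g-1}-2 .
\]
The positive constants $\gamma_0,\gamma_2$ are defined in \eqref{gamma}, and $A\simeq B$ means that $A/B\to1$ as $t\to T$.

\begin{thm}\label{Thm1}
Let $L\geq1$ and $\delta\in(0,1)$. Let $v\in C_c^\infty(\R^5)$ be symmetric and equal to $-1$ near the origin. There exist $T>0$, a symmetric classical solution $u\in C([0,T);H^1\cap L^\infty)$ of \eqref{eq} with smooth initial data, and positive functions $\lambda_0,\lambda_g,\mu_g,d_g\in C^1([0,T))$, $1\leq g\leq L$, with the following properties.
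\begin{enumerate}[\rm(i)]
\item The solution has the form
\begin{equation}\label{tree}
 u(t)=\Q_{\lambda_0,0}+\sum_{g=1}^L(-1)^g\big(\Q_{\lambda_g,0}+\Q_{\mu_g,d_g}+\Q_{\mu_g,-d_g}\big)+\varphi(t),
\end{equation}
where $\varphi(t)$ converges in $H^1(\R^5)$, as $t\to T$, to a continuous function $u_*$ with $\|u_*-v\|_{H^1}+\|u_*-v\|_\infty<\delta$.
\item The parameters satisfy $\lambda_0\simeq\gamma_0^2u_*(0)^2(T-t)^2$ and, for $1\leq g\leq L$,
\[
 d_g\simeq\frac{3a_{g-1}-1}{\gamma_2}\,\frac{\lambda_{g-1}^3}{T-t},\qquad
 \lambda_g\simeq\Big(\frac{15}{16}\Big)^{\frac23}\frac{d_g^2}{15\lambda_{g-1}},\qquad
 \mu_g\simeq\Big(\frac12\Big)^{\frac23}\frac{d_g^2}{15\lambda_{g-1}}.
\]
In particular $\lambda_g$ and $\mu_g$ are asymptotic to positive multiples of $(T-t)^{a_g}$.
\item The origin is the only blowup point, and $\|u(t)\|_\infty\simeq\mu_L^{-3/2}$.
\end{enumerate}
\end{thm}

\begin{rem}
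By {\rm(ii)},
\[
 \sqrt{T-t}\gg\lambda_0\gg d_1\gg\lambda_1,\mu_1\gg d_2\gg\lambda_2,\mu_2\gg\dots\gg d_L\gg\lambda_L,\mu_L .
\]
Thus generation $g$ lies deep in the core of the central bubble of generation $g-1$. For $L=1$ the lengths $\lambda_0$, $d_1$, $\lambda_1$ are of order $(T-t)^2$, $(T-t)^5$, $(T-t)^8$. By {\rm(i)} the solution is bounded in $H^1$. Hence the one-bubble theorem of {\rm\cite{Kim}} is false for $n=5$ if radial symmetry is replaced by axial and reflection symmetry.
\end{rem}

\begin{rem}
The norm $\|u(t)\|_\infty$ is of order $(T-t)^{-3k}$ with the integer $k=a_L/2$. The one-bubble solutions of {\rm\cite{Ha5}} also have these rates. So the blowup rate does not determine the structure of the singularity.
\end{rem}

\begin{rem}
The formal argument of Section {\rm\ref{S4}} has analogues for $n=4$ and $n=6$, with the solutions of {\rm\cite{Sch}} and {\rm\cite{Ha6}} as roots. We prove nothing in those dimensions. Nor do we classify the possible trees for $n=5$.
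\end{rem}

The starting point is the mechanism of \cite{FHV,Ha6}: a bubble shrinks when it sits on a background of the opposite sign. We use the core of another bubble as that background. A single inner bubble would then collapse long before the outer one. The new point is to insert a group of bubbles whose own fields cancel the background at each of their centers. The group can then shrink only through the attraction between its members, which is so weak that it survives exactly as long as its parent. Balanced configurations of bubbles are familiar from stationary problems, see for example \cite{DMPP}.

The proof is a direct a priori estimate in a weighted supremum norm. The division into inner and outer regions follows \cite{CdPM,dPMW5,Ha6}. In the inner regions (Section \ref{S6}) we combine compactness with a Liouville lemma, a device used in \cite{DdPW}. In the outer region (Section \ref{S7}) one explicit supersolution controls all generations at once. The laws of the parameters (Section \ref{S8}) are obtained after correcting them, as in \cite{CMR,KM1}. Finally (Section \ref{S9}), $3L+2$ unstable directions are removed by the topological argument of \cite{BK,CMM}.

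\section{Preliminary}
\subsection{Notations}
We write $f(u)=|u|^{4/3}u$, $\tau=T-t$ and $\langle y\rangle=1+|y|$. The product of $L^2(\R^5)$ is $(\cdot,\cdot)$. We fix $\eta\in C^\infty(\R;[0,1])$ with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $L$ and $v$, but not on $T$ or $t$. The time $T$ is always assumed small. We use the inequalities
\begin{equation}\label{taylor}
\begin{split}
 |f'(a+b)-f'(a)|&\lesssim|a|^{\frac13}|b|+|b|^{\frac43},\\
 |f(a+b)-f(a)-f'(a)b|&\lesssim|a|^{\frac13}b^2+|b|^{\frac73}.
\end{split}
\end{equation}

\subsection{Linearization around the ground state}
Let
\[
 H=\Delta+V,\qquad V=f'(\Q),\qquad \Z_0=\tfrac32\Q+y\cdot\nabla\Q,\qquad \Z_1=\pa_1\Q .
\]
We rely on the following classical facts \cite{Rey,DM}. The operator $H$ is self-adjoint in $L^2(\R^5)$ with domain $H^2$. Its kernel is spanned by $\Z_0,\pa_1\Q,\dots,\pa_5\Q$. It has a simple eigenvalue $e_*>0$ with a positive radial eigenfunction $Y$, and $H\leq0$ on $Y^\perp$. Both $Y$ and $\nabla Y$ decay exponentially.

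With $\kappa=15^{3/2}$ we have $\Q=\kappa|y|^{-3}+O(|y|^{-5})$. Put $c_\Q=\int f(\Q)$, $A_m=\|\Z_m\|_2^2$ and
\begin{equation}\label{gamma}
 \gamma_0=\frac{3c_\Q}{4A_0},\qquad \gamma_1=\frac{c_\Q}{A_1},\qquad \gamma_2=\frac{93\gamma_1}{64\kappa}.
\end{equation}
For $W=\Q_{\lambda,\xi}$ we have $\int f(W)=c_\Q\lambda^{3/2}$. Differentiation in $\lambda$, and an integration by parts in $x_1$, give
\begin{equation}\label{moments}
 (f'(W),\pa_\lambda W)=\tfrac32c_\Q\lambda^{\frac12},\qquad
 (f'(W)(x_1-\xi),\pa_\xi W)=c_\Q\lambda^{\frac32}.
\end{equation}

We fix $\omega_0,\omega_1\in C_c^\infty(\{\frac12<|y|<1\})$ with $\omega_0$ and $\omega_1/y_1$ radial, and a radial $\zeta\in C_c^\infty(\{1<|y|<2\})$, such that
\[
 \int\omega_m=0,\qquad(\Z_m,\omega_{m'})=\delta_{mm'},\qquad(\zeta,Y)=1 .
\]

\subsection{A Liouville lemma}
\begin{lem}\label{Liou}
Let $c_0,c_1\in L^\infty(-\infty,0)$, and let $\psi=\psi(y_1,|y'|,s)$ be a continuous weak solution of
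\[
 \psi_s=H\psi+c_0(s)\Z_0+c_1(s)\Z_1\qquad\text{in }\R^5\times(-\infty,0).
\]
Assume that $|\psi|\leq C\langle y\rangle^{-1}$ and $(\psi,Y)=(\psi,\omega_0)=(\psi,\omega_1)=0$ for all $s$. Then $\psi=0$.
\end{lem}

\begin{proof}
For $s_0<0$ put $\Psi=\psi-\sum_m(\int_{s_0}^sc_m)\Z_m$. This function solves $\Psi_s=H\Psi$, so it is smooth, and $z=\Psi_s$ does not depend on $s_0$. Given $y_0$, let $\varrho=\langle y_0\rangle/2$. Since $|\Z_m|\lesssim\langle y\rangle^{-3}$, we have $|\Psi|\leq C\varrho^{-1}$ on $B(y_0,\varrho)\times(s_0-\varrho^2,s_0]$. Scaled interior estimates give $|z(y_0,s_0)|\leq C\varrho^{-3}$.

Hence $z(s)$ is bounded in $L^2$, and $z(s)=e^{(s-s')H}z(s')$ for $s'<s$ by uniqueness of bounded solutions. Moreover $(z,Y)=0$, because $(\Psi,Y)=0$. The spectral theorem gives $\|Hz(s)\|_2\leq C/(s-s')$. Letting $s'\to-\infty$, we find $z_s=Hz=0$. By the symmetry in $y'$, $z=b_0\Z_0+b_1\Z_1$ with constants $b_m$.

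It follows that $\psi(s)-\psi(s')$ is a combination of $\Z_0$ and $\Z_1$. It is orthogonal to $\omega_0$ and $\omega_1$, so it vanishes. Thus $\psi$ is independent of $s$, and $H\psi=b_0\Z_0+b_1\Z_1$. Testing with $\eta(|y|/R)\Z_m$ gives
\[
 b_m\int\eta(|y|/R)\Z_m^2=O(R^{-1}),
\]
and therefore $b_m=0$. Now $\psi$ is the Newtonian potential of $V\psi=O(\langle y\rangle^{-5})$. Hence $\psi=O(\langle y\rangle^{-3}\log(2+|y|))$ and $\psi\in H^2$. So $\psi$ lies in the kernel of $H$, and the symmetry and the orthogonality conditions give $\psi=0$.
\end{proof}

\section{Formal derivation of blowup speed}\label{S4}
The computations of this section are heuristic. Only the definitions \eqref{defP}, \eqref{Phi} and \eqref{ref}, and their elementary properties, enter the proof.

\subsection{A bubble in an external field}
Suppose that $u\approx\iota W+h$ near a bubble $W=\Q_{\lambda,\xi}$, where $\iota=\pm1$ and $h$ varies slowly at the scale $\lambda$. Then $\iota W_t\approx f'(W)h$ modulo the range of the linearized operator. Projecting on its kernel and using \eqref{moments}, we obtain
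\begin{equation}\label{law}
 \frac{d}{dt}\sqrt\lambda=\gamma_0\,\iota h(\xi e_1),\qquad \dot\xi=\gamma_1\lambda^{\frac32}\,\iota\pa_1h(\xi e_1).
\end{equation}
For the root we have $\iota=1$ and $h\approx-1$, so $\lambda_0\approx(\gamma_0\tau)^2$.

Place a bubble of the opposite sign in the core of the root. It sees the field $\iota h\approx-\lambda_0^{-3/2}$ and collapses within a time $O(\lambda_0^2)\ll\tau$. This explains the absence of radial trees.

\subsection{A balanced triple}
Consider instead generation $g$ in \eqref{tree}. Its parent contributes $-\lambda_{g-1}^{-3/2}$ to $\iota h$, while each member contributes positively at the centers of the other two. Define
\begin{equation}\label{defP}
 \ell_g=\frac{d_g^2}{15\lambda_{g-1}},\qquad P=(P_1,P_2)=\big((\lambda_g/\ell_g)^{\frac12},(\mu_g/\ell_g)^{\frac12}\big).
\end{equation}
The values of $\iota h$ at $0$ and at $d_ge_1$ are approximately the two components of $\lambda_{g-1}^{-3/2}\Phi(P)$, where
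\begin{equation}\label{Phi}
 \Phi(P)=\big(2P_2^3-1,\ P_1^3+\tfrac18P_2^3-1\big),\qquad P^*=\big((\tfrac{15}{16})^{\frac13},(\tfrac12)^{\frac13}\big).
\end{equation}
We have $\Phi(P^*)=0$ and $\det D\Phi(P^*)=-18(P_1^*P_2^*)^2<0$. Thus $D\Phi(P^*)$ has real eigenvalues $k_+>0>k_-$. We fix corresponding eigenvectors ${\bf e}_\pm$.

The second law in \eqref{law} becomes
\[
 \frac{d}{dt}\frac1{d_g}=\frac{3\gamma_1}{\kappa}P_2^3\Big(P_1^3+\frac{P_2^3}{16}\Big)\lambda_{g-1}^{-3},
\]
and at $P=P^*$ the right-hand side equals $\gamma_2\lambda_{g-1}^{-3}$. So a balanced triple collapses exactly when $\int\lambda_{g-1}^{-3}dt$ diverges, that is, together with its parent.

\subsection{Reference functions}
These laws are solved by $\lambda_0^*=(\gamma_0\tau)^2$ and
\begin{equation}\label{ref}
 d_g^*=\frac{3a_{g-1}-1}{\gamma_2}\frac{(\lambda_{g-1}^*)^3}{\tau},\qquad
 \lambda_g^*=\frac{(P_1^*d_g^*)^2}{15\lambda_{g-1}^*},\qquad
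 \mu_g^*=\frac{(P_2^*d_g^*)^2}{15\lambda_{g-1}^*}.
\end{equation}
Indeed $\lambda_g^*$ and $\mu_g^*$ are constant multiples of $\tau^{a_g}$, $d_g^*$ is a constant multiple of $\tau^{3a_{g-1}-1}$, and $\frac{d}{dt}(1/d_g^*)=\gamma_2(\lambda_{g-1}^*)^{-3}$.

\section{Formulation}\label{S5}
\subsection{Setting}
We label the bubbles by $I=\{0,\dots,L\}\cup\{1^\pm,\dots,L^\pm\}$. The bubbles $0,\dots,L$ are \emph{central} and the others are \emph{lateral}. If $i$ is $g$ or $g^\pm$, we write $|i|=g$. We write $j\succ i$ if $i$ is central and $|j|>|i|$, that is, if $j$ lies inside $i$. Put
\[
 \iota_i=(-1)^{|i|},\qquad \xi_g=0,\qquad \xi_{g^\pm}=\pm d_g,\qquad \lambda_{g^\pm}=\mu_g,\qquad W_i=\Q_{\lambda_i,\xi_i}.
\]
We also write $q_i^0=\lambda_i$, $q_i^1=\xi_i$ and $Z_i^m=\pa W_i/\pa q_i^m$. If $u=U+\varphi$ with $U=\sum_i\iota_iW_i$, then
\begin{equation}\label{phi}
 \varphi_t=\Delta\varphi+F,\qquad F={\cal N}-U_t,\qquad {\cal N}=f(u)-\sum_i\iota_if(W_i).
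\end{equation}

The sizes in generation $g\geq0$ are measured by the following powers of $\tau$, where $\Lambda_{-1}=1$:
\begin{gather*}
 \Lambda_g=\tau^{a_g},\qquad \ep_g=(\Lambda_g/\Lambda_{g-1})^{\frac12},\qquad D_g=\Lambda_g/\ep_g,\\
 B_g=\Lambda_{g-1}^{-\frac32},\qquad S_g=B_g\Lambda_g,\qquad \nu_g=B_g\Lambda_g^{\frac12}.
\end{gather*}
Here $\Lambda_g$ is the size of the bubbles and $B_g\geq1$ is the size of their background. For $g\geq1$, $D_g\sim d_g^*$ is their distance. Comparing exponents, one finds for $g\geq0$
\begin{equation}\label{rel1}
\begin{gathered}
 D_g=\ep_g\Lambda_{g-1},\qquad B_g=\Lambda_g^{\frac32}D_g^{-3},\qquad \nu_gD_g^2=\ep_g\Lambda_g,\\
 \ep_g\leq\tau,\qquad \nu_g\leq\tau,\qquad S_g\leq\tau^2,\qquad \nu_g/\Lambda_g\geq1/\tau,
\end{gathered}
\end{equation}
and for $g\geq1$
\begin{equation}\label{rel2}
 \ep_g\leq\tau^3,\qquad B_{g-1}\leq\tau^3B_g,\qquad S_g\leq\tau^3\Lambda_{g-1}.
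\end{equation}
We write $\Lambda_i$ for $\Lambda_{|i|}$, and similarly for the other sizes. Our weights are
\begin{gather*}
 \rho_i=|x-\xi_ie_1|,\qquad r_i=\Lambda_i+\rho_i,\\
 w_i=\frac{S_i}{r_i},\qquad G_i=\frac{S_i}{r_i^3},\qquad w=\sum_iw_i,\qquad G=\sum_iG_i .
\end{gather*}

Let $\varphi_i(y,t)=\varphi(\xi_ie_1+\lambda_iy,t)$. The parameters are determined by
\begin{equation}\label{orth}
 (\varphi_i,\omega_m)=0\qquad(i\in I,\ m=0,1).
\end{equation}
For symmetric $u$ these are $3L+1$ conditions on the $3L+1$ parameters $\lambda_0,\lambda_g,\mu_g,d_g$. The component of $\varphi$ along the unstable eigenfunction of the bubble $i$ is
\[
 \beta_i=B_i^{-1}(\varphi_i,Y).
\]
We put $M=|\log T|$ and $K=\|v\|_\infty+1$. Note that $M^k\tau^\theta\leq M^kT^\theta$ is small for all fixed $k,\theta>0$. We shall propagate the following conditions.
\begin{enumerate}
\item[(A)] The ratios $\lambda_g/\lambda_g^*$, $\mu_g/\mu_g^*$ and $d_g/d_g^*$ lie in $[\frac12,2]$.
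\item[(B)] $|\varphi|\leq K+Mw$ on $\R^5$.
\item[(C)] $|\beta_i|\leq M^{1/2}$ for all $i\in I$.
\end{enumerate}

\subsection{Initial data}\label{S5.2}
Let $\alpha\in[-2,2]^{3L+2}$ have the components $\alpha_i$ ($i\in I$, with $\alpha_{g^-}=\alpha_{g^+}$) and $\alpha_g'$ ($0\leq g\leq L$). At $t=0$ we take
\[
 \lambda_0=T^2(\gamma_0+T^{\frac13}\alpha_0')^2,\qquad d_g=d_g^* .
\]
We then define $\lambda_g,\mu_g$ successively by \eqref{defP} with $P=P^*+T^{1/3}\alpha_g'{\bf e}_+$. Finally we put $u_0=U(0)+\varphi(0)$ with
\begin{equation}\label{data}
 \varphi(x,0)=v(x)+M^{\frac12}\sum_i\alpha_iB_i\,\zeta\Big(\frac{x-\xi_ie_1}{\lambda_i}\Big).
\end{equation}
The ratios in (A) are $1+O(T^{1/3})$ at $t=0$, and
\begin{equation}\label{data2}
 |\varphi(0)-v|\lesssim M^{\frac12}w(0).
\end{equation}
On each annulus $\lambda_i/2<\rho_i<\lambda_i$ all terms of the sum in \eqref{data} vanish and $v=-1$. Hence \eqref{orth} holds at $t=0$.

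The function $u_0$ is symmetric and lies in every $H^k$. Let $u$ be the corresponding maximal solution. It is symmetric, and it depends continuously on $\alpha$ on compact subintervals of its life span.

\subsection{Interaction of the bubbles}
In this subsection we assume (A). Then
\begin{equation}\label{size}
 W_i\sim\Lambda_i^{\frac32}r_i^{-3},\qquad f'(W_i)\sim\Lambda_i^2r_i^{-4},\qquad |Z_i^m|\lesssim\Lambda_i^{\frac12+m}r_i^{-3-m}\leq G_i/\nu_i .
\end{equation}
Fix $c_*\in(0,1)$ such that $8c_*D_g\leq d_g^*$ for $g\geq1$, and let $\Omega_i=\{\rho_i\leq2c_*D_i\}$. If $j\neq i$ and $j\not\succ i$, then
\begin{equation}\label{far}
 r_j\gtrsim D_i,\qquad W_j\lesssim B_i,\qquad w_j\lesssim\tau B_i,\qquad G_j\lesssim\tau B_iD_i^{-2}\qquad\text{in }\Omega_i .
\end{equation}
Indeed, for $|j|<|i|$ we have $r_j\geq\Lambda_{|i|-1}$ and $w_j\leq B_j$. For $|j|\geq|i|$ the center of $j$ is at distance $\gtrsim D_i$ from $\Omega_i$, and $S_j\leq S_i=\ep_iB_iD_i$. If $j\succ i$, then \eqref{rel1} and \eqref{rel2} give
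\begin{equation}\label{inside}
 |\xi_j|+\Lambda_j\lesssim\tau^3\Lambda_i,\qquad S_j\leq\tau^3\Lambda_i,\qquad \Lambda_j^{\frac32}\leq\tau^3\Lambda_i^3 .
\end{equation}

Let ${\cal A}_i(R)=\{\Lambda_i/R\leq\rho_i\leq R\Lambda_i\}$. If $T$ is small depending on $R$, then \eqref{far} and \eqref{inside} imply, for $j\neq i$,
\begin{equation}\label{ann}
 w_j+\Lambda_i^2G_j\leq C_R\tau B_i,\qquad f'(W_j)\leq C_R\Lambda_i^{-2}\qquad\text{in }{\cal A}_i(R).
\end{equation}
We also need an integrated version. For each fixed $c>0$ and $j\neq i$,
\begin{equation}\label{intY}
 \int(w_j+\Lambda_i^2G_j)(\xi_ie_1+\lambda_iy)\,e^{-c|y|}dy\lesssim\tau B_i .
\end{equation}
For $|j|<|i|$ this follows from $w_j+\Lambda_i^2G_j\leq2B_j$. For $|j|\geq|i|$, let $y_j=(\xi_j-\xi_i)e_1/\lambda_i$. The integrand is at most $CS_j\Lambda_i^{-1}(|y-y_j|^{-1}+|y-y_j|^{-3})e^{-c|y|}$. If $|j|>|i|$ we use $S_j\leq\tau^3\Lambda_i$, and if $|j|=|i|$ we use $|y_j|\gtrsim1/\ep_i$.

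\begin{lem}\label{Lint}
Under {\rm(A)} the following bounds hold on $\R^5$.
\begin{enumerate}[\rm(i)]
\item $w\lesssim\tau(1+\sum_iW_i)$ and $w\lesssim\tau^{5/4}+\tau^{3/2}G$.
\item $B_if'(W_i)\lesssim G_i$, and $f'(W_i)w_j\lesssim\tau G$ for $j\neq i$.
\item $|f(U)-\sum_i\iota_if(W_i)|\lesssim G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g=|i|$. If $r_i\leq D_i$, then $w_i\lesssim\ep_iW_i$. If $r_i\geq D_i$, then $w_i\leq\ep_iB_i$, which equals $\tau$ for $g=0$. For $g\geq1$ we have $B_i\lesssim W_{g-1}$ where $r_i\leq\Lambda_{g-1}$, and $w_i\leq\tau^3$ where $r_i\geq\Lambda_{g-1}$. This proves the first bound. The second follows by separating the cases $r_i\leq\tau^{3/4}$ and $r_i\geq\tau^{3/4}$.

(ii) The first bound is clear from \eqref{size}. It implies the second wherever $w_j\leq\tau B_i$, in particular everywhere if $|j|<|i|$. Suppose that $w_j>\tau B_i$. If $|j|=|i|$, then $r_j\leq\Lambda_i/\tau\leq\tau^2D_i$, and so $r_i\gtrsim D_i$. If $|j|>|i|$, then $r_j\leq S_j/\tau\leq\tau^2\Lambda_i$. In both cases $f'(W_i)r_j^2\lesssim\tau$, that is, $f'(W_i)w_j\lesssim\tau G_j$.

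(iii) At a given point choose $i$ with $W_i$ maximal. The left-hand side is at most $C\sum_{j\neq i}f'(W_i)W_j$. If $|j|<|i|$, then $W_j\lesssim B_i$. The same is true if $|j|=|i|$, since $W_j\leq W_i$ and $r_i+r_j\gtrsim D_i$. These terms are $\lesssim G_i$ by (ii). If $|j|>|i|$, then
\[
 f'(W_i)W_j\lesssim\Lambda_{|j|-1}^{-2}\Lambda_j^{\frac32}r_j^{-3}=\ep_jG_j. \qedhere
\]
\end{proof}

\begin{lem}\label{LN}
Under {\rm(A)} and {\rm(B)} we have $|\varphi|\lesssim1+G$ and, for each $i\in I$,
\begin{gather}
 |{\cal N}|\lesssim|\varphi|+G+\sum_jf'(W_j)|\varphi|\lesssim|\varphi|+MG,\label{N1}\\
 |{\cal N}-f'(W_i)\varphi|\lesssim G_i+M^2\Big(1+\sum_{j\neq i}G_j\Big).\label{N2}
\end{gather}
\end{lem}

\begin{proof}
By (B) and Lemma \ref{Lint},
\begin{equation}\label{aux}
 |\varphi|\lesssim1+M\tau\sum_jW_j,\qquad |\varphi|\lesssim1+M\tau G,\qquad f'(W_j)|\varphi|\lesssim MG_j+M\tau G .
\end{equation}
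Hence $|f(u)-f(U)|\lesssim(1+\sum_jf'(W_j))|\varphi|$, and \eqref{N1} follows from Lemma \ref{Lint} (iii).

For \eqref{N2} put $E=|\varphi|+\sum_{j\neq i}W_j$. By \eqref{taylor}, Young's inequality and the first bound in \eqref{aux},
\begin{align*}
 |f(u)-f(U)-f'(W_i)\varphi|
 &\lesssim\big(M^{-1}W_i^{\frac43}+M^{\frac13}E^{\frac43}\big)|\varphi|\\
 &\lesssim M^{-1}f'(W_i)|\varphi|+M^{\frac13}\Big(1+\sum_{j\neq i}f'(W_j)\Big)|\varphi| .
\end{align*}
We conclude by the other two bounds in \eqref{aux} and Lemma \ref{Lint} (iii).
\end{proof}

\section{Inner solution}\label{S6}
Put
\[
 N_R(t)=\max_i\,\sup_{{\cal A}_i(R)}\frac{|\varphi(t)|}{B_i}.
\]
Fix $R_0$ such that (A) implies $\{\lambda_i/2\leq\rho_i\leq\lambda_i\}\subset{\cal A}_i(R_0)$. Conditions (A) and (B), together with \eqref{ann}, give $N_{R_0}\lesssim M$. The aim of this section is to improve this to $N_R=o(M)$.

\subsection{Choice of the parameters}
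\begin{lem}\label{Lmod}
Suppose that {\rm(A)}, {\rm(B)} and \eqref{orth} hold at some time. Then \eqref{orth} determines the parameters near that time as $C^1$ functions of $t$, which depend continuously on $\alpha$. At that time,
\begin{equation}\label{speed}
 |\dot\lambda_i|+|\dot\xi_i|\lesssim(1+N_{R_0})\nu_i\lesssim M\nu_i,\qquad |\pa_tW_i|\lesssim(1+N_{R_0})G_i .
\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{orth} in $t$ gives the linear system
\[
 \sum_j\iota_j\int\pa_tW_j\,\omega_m\,dy
 +\frac1{\lambda_i}\int\varphi_i\,{\rm div}\big((\dot\xi_ie_1+\dot\lambda_iy)\omega_m\big)dy
 =\int(\Delta_x\varphi+{\cal N})\,\omega_m\,dy,
\]
in which functions of $x$ are evaluated at $\xi_ie_1+\lambda_iy$. The term $j=i$ equals $-\iota_i\lambda_i^{-5/2}\dot q_i^m$. Divide the equation by $\nu_i\lambda_i^{-5/2}\sim B_i\Lambda_i^{-2}$, and take $\dot q_j^m/\nu_j$ as unknowns.

The terms $j\neq i$ then have coefficients $O(\tau)$ by \eqref{size} and \eqref{ann}. The term containing $\varphi_i$ has coefficients $O(M\nu_i\Lambda_i)$. Thus the matrix is a small perturbation of a diagonal matrix with entries $\pm1$, and the implicit function theorem applies. After moving the Laplacian onto $\omega_m$, the normalized right-hand side is $O(1+N_{R_0})$ by \eqref{N1} and \eqref{ann}. This gives \eqref{speed}.
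\end{proof}

From now on the parameters are those obtained by continuation from Section \ref{S5.2}. Under (A) and (B), the bounds \eqref{N2} and \eqref{speed} give
\begin{equation}\label{Fi}
 |F-f'(W_i)\varphi+\iota_i\pa_tW_i|\lesssim G_i+M^2\Big(1+\sum_{j\neq i}G_j\Big).
\end{equation}
The coefficient of $G_i$ here is independent of $M$. Both of the next two lemmas depend on this.

\subsection{The unstable modes}
\begin{lem}\label{Lbeta}
Under {\rm(A)} and {\rm(B)} we have $\lambda_i^2\dot\beta_i=e_*\beta_i+O(1)$.
\end{lem}

\begin{proof}
Since $HY=e_*Y$ and $(\Z_m,Y)=0$, equation \eqref{phi} yields
\begin{align*}
 \lambda_i^2\frac{d}{dt}(\varphi_i,Y)
 ={}&e_*(\varphi_i,Y)+\lambda_i^2\int\big(F-f'(W_i)\varphi+\iota_i\pa_tW_i\big)Y\,dy\\
 &-\lambda_i\int\varphi_i\,{\rm div}\big((\dot\xi_ie_1+\dot\lambda_iy)Y\big)dy .
\end{align*}
The first integral term is $O(B_i)$ by \eqref{Fi} and \eqref{intY}. The second is $O(M^2\nu_i\Lambda_iB_i)$ by (B), \eqref{intY} and \eqref{speed}. Finally $|\beta_i|\lesssim M$, so the derivative of $B_i^{-1}$ contributes $O(M\Lambda_i^2/\tau)$ to $\lambda_i^2\dot\beta_i$.
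\end{proof}

\subsection{Estimate near the bubbles}
\begin{lem}\label{Lcore}
Let $R\geq R_0$ and $\vartheta>0$, and let $T$ be small depending on $R$ and $\vartheta$. If {\rm(A)}, {\rm(B)} and {\rm(C)} hold on $[0,t_1]$ with $t_1<T$, then $N_R\leq\vartheta M$ on $[0,t_1]$.
\end{lem}

\begin{proof}
Otherwise there are $T_k\to0$, solutions satisfying (A)--(C) on $[0,t_k]$, and a fixed $i$ such that $\sup_{{\cal A}_i(R)}|\varphi(t_k)|>\vartheta MB_i(t_k)$. Put
\[
 \psi_k(y,s)=\frac{\varphi\big(\xi_i(t_k)e_1+\lambda_i(t_k)y,\ t_k+\lambda_i(t_k)^2s\big)}{MB_i(t_k)}
\]
for $-s_k\leq s\leq0$, where $s_k=t_k/\lambda_i(t_k)^2$. For $s<-s_k$ put $\psi_k(s)=\psi_k(-s_k)$.

On a bounded interval of $s$, the time $t$ varies by $O(\tau^4)$. So all the sizes $\Lambda_j,B_j,S_j$ change by a factor $1+o(1)$. By \eqref{speed}, $\lambda_i$ and $\xi_i$ change by $O(M\nu_i\Lambda_i^2)=o(\Lambda_i)$.

Consider a compact subset of $(\R^5\setminus\{0\})\times(-\infty,0]$. On it, (B) and \eqref{ann} give
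\[
 |\psi_k|\leq C\langle y\rangle^{-1}+o(1),
\]
with $C$ independent of the compact set. For $s>-s_k$, the bounds \eqref{Fi} and \eqref{ann} give
\begin{equation}\label{psik}
 \pa_s\psi_k=H\psi_k+c_{0,k}(s)\Z_0+c_{1,k}(s)\Z_1+o(1),
\end{equation}
where $c_{m,k}=\iota_i\dot q_i^m/(M\lambda_i^{1/2}B_i)$ is bounded by \eqref{speed}. Indeed, after rescaling, the right-hand side of \eqref{Fi} becomes $O(M^{-1}+M\tau)$. Along a subsequence on which $s_k$ is bounded, \eqref{data} shows that $\psi_k(-s_k)\to0$ in $C^2_{\rm loc}(\R^5\setminus\{0\})$. Hence \eqref{psik} also holds for $s<-s_k$, with $c_{m,k}=0$.

By interior parabolic estimates, a subsequence converges locally uniformly in $(\R^5\setminus\{0\})\times(-\infty,0]$ to a function $\psi$ with $|\psi|\leq C\langle y\rangle^{-1}$. We may assume that $c_{m,k}\to c_m$ weakly-$*$ in $L^\infty$. The limit solves the equation of Lemma \ref{Liou} for $y\neq0$. Since $\psi$ is bounded, testing with the factor $1-\eta(|y|/\epsilon)$ produces an error $O(\epsilon^3)$. So the equation holds across $y=0$, and $\psi$ extends continuously.

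Condition \eqref{orth} gives $(\psi,\omega_m)=0$. Condition (C) gives $\beta_i/M\to0$. By \eqref{intY} the weights $w_j$ with $j\neq i$ contribute $o(1)$ to $\int|\psi_k|Y$, so we may pass to the limit and obtain $(\psi,Y)=0$. Lemma \ref{Liou} now gives $\psi=0$, also at $s=0$ by continuity. But $\sup|\psi_k(\cdot,0)|>\vartheta$ on a fixed compact subset of $\R^5\setminus\{0\}$, which is a contradiction.
\end{proof}

\section{Outer solution}\label{S7}
Put
\[
 \bar G=\sum_i\frac{S_i}{\rho_ir_i^2}\geq G .
\]
The function $w$ is Lipschitz on $\R^5\times[0,t_1]$ for $t_1<T$, and its Laplacian is locally integrable.

\begin{lem}\label{Lbar}
Under {\rm(A)} and {\rm(B)} we have $(\pa_t-\Delta)w\geq\bar G-1$.
\end{lem}

\begin{proof}
In $\R^5$,
\[
 -\Delta\frac1{r_i}=\frac4{\rho_ir_i^2}-\frac2{r_i^3}\geq\frac2{\rho_ir_i^2}.
\]
By \eqref{speed}, $|\pa_tw_i|\lesssim S_i/(\tau r_i)+M\tau S_i/r_i^2$. This is $O(\tau^{1/2}G_i)$ for $r_i\leq\tau^{3/4}$, and $O(\tau^{1/4})$ for $r_i\geq\tau^{3/4}$.
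\end{proof}

\begin{lem}\label{Lout}
If {\rm(A)}, {\rm(B)} and {\rm(C)} hold on $[0,t_1]$ with $t_1<T$, then
\begin{equation}\label{improved}
 |\varphi-v|\leq\tfrac12Mw+CMT\qquad\text{in }\R^5\times[0,t_1].
\end{equation}
\end{lem}

\begin{proof}
Let $R\geq R_0$. In ${\cal A}_i(R)$ we have $f'(W_i)|\varphi|\lesssim N_RG_i$. Outside ${\cal A}_i(R)$,
\[
 f'(W_i)w_i\lesssim\frac{\rho_i\Lambda_i^2}{r_i^3}\cdot\frac{S_i}{\rho_ir_i^2}\leq\frac{\bar G}{R}.
\]
So (B) and Lemma \ref{Lint} (ii) give $f'(W_i)|\varphi|\lesssim(1+M/R)\bar G$ there. With \eqref{N1} and \eqref{speed} we obtain
\[
 |(\pa_t-\Delta)(\varphi-v)|=|F+\Delta v|\leq C+C\Big(1+N_R+\frac MR\Big)\bar G,
\]
where $C$ is independent of $R$. By \eqref{data2}, Lemma \ref{Lbar} and the comparison principle for bounded weak solutions of the heat equation,
\[
 |\varphi-v|\leq C\Big(M^{\frac12}+\sup_{[0,t_1]}N_R+\frac MR\Big)(w+t)+Ct .
\]
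We first fix $R$ large, and then apply Lemma \ref{Lcore} with $\vartheta$ small. For small $T$ the factor in front of $w+t$ is at most $M/2$.
\end{proof}

\section{Motion of the bubbles}\label{S8}
Throughout this section we assume (A) and (B). The bound \eqref{speed} is too rough to give the laws \eqref{law}, so we correct the parameters. Let $\chi_i=\eta(\rho_i/(c_*D_i))$, which is supported in $\Omega_i$, and put
\[
 \tilde q_i^m=q_i^m+\iota_iA_m^{-1}(\varphi,\chi_iZ_i^m),\qquad
 h_i=\sum_{j\neq i,\ j\not\succ i}\iota_jW_j .
\]
The value $m=1$ is used only for lateral $i$. We denote the corrected parameters by $\tilde\lambda_i$, $\tilde\xi_i$, and in particular by $\tilde\lambda_g,\tilde\mu_g,\tilde d_g$. Let $\Sigma_i=\{c_*D_i\leq\rho_i\leq2c_*D_i\}$. By \eqref{far} and \eqref{inside},
\begin{equation}\label{shell}
 w\lesssim\tau B_i\qquad\text{in }\Sigma_i .
\end{equation}

\begin{lem}\label{Llaw}
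We have $|\tilde q_i^m-q_i^m|\lesssim M\ep_i^{1+m}\Lambda_i$. For $|i|\geq1$,
\begin{align}
 \frac{d\tilde\lambda_i}{dt}&=2\gamma_0\lambda_i^{\frac12}\iota_ih_i(\xi_ie_1)+O(\tau^{\frac12}\nu_i),\label{law0}\\
 \frac{d\tilde\xi_i}{dt}&=\gamma_1\lambda_i^{\frac32}\iota_i\pa_1h_i(\xi_ie_1)+O(\tau^{\frac12}\nu_i\ep_i)\qquad(i\text{ lateral}).\label{law1}
\end{align}
For the root and any constant $c\in[-K,K]$,
\begin{equation}\label{lawroot}
 \frac{d}{dt}\tilde\lambda_0^{\frac12}=\gamma_0c+O\Big(\sup_{\Sigma_0}|\varphi-c|+\tau^{\frac12}\Big).
\end{equation}
\end{lem}

\begin{proof}
We drop the index $i$ from $W,\Lambda,D,B,\ep,\nu,\chi,h,r,\rho$, and we write $Z=Z_i^m$. Define
\[
 {\cal E}={\cal N}-f'(W)(\varphi+h),\qquad E=\sum_{j\succ i}(W_j+Mw_j).
\]
Note that $E=0$ for lateral $i$, and hence whenever $m=1$. From \eqref{phi},
\begin{align}
 \frac{d}{dt}(\varphi,\chi Z)+\iota_i(W_t,\chi Z)
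 ={}&(f'(W)h,\chi Z)+\big(\varphi,(\Delta+f'(W))(\chi Z)\big)\notag\\
 &+(\varphi,\pa_t(\chi Z))-\sum_{j\neq i}\iota_j(\pa_tW_j,\chi Z)+({\cal E},\chi Z).\label{id}
\end{align}
Call a term \emph{negligible} if it is $O(M^3\tau\nu\ep^m)$, and recall that $M^3\tau\lesssim\tau^{1/2}$. We use
\begin{equation}\label{basic}
\begin{gathered}
 \int_{\Omega_i}\Lambda^{\frac12+m}r^{-3-m}dx\lesssim\Lambda^{\frac12}D^2\ep^m,\qquad
 \int_{\Omega_i}r_j^{-1}r^{-3}dx\lesssim D,\\
 \int_{\R^5}r_j^{-s}r^{-s'}dx\lesssim\Lambda^{5-s-s'}\qquad(0\leq s<5<s+s').
\end{gathered}
\end{equation}

\emph{Step 1: the correction.} In $\Omega_i$ we have $|\varphi|\lesssim MB+M\sum_{j\succ i}w_j$ by \eqref{far}. Hence \eqref{basic}, \eqref{inside} and \eqref{rel1} give
\[
 \int_{\Omega_i}|\varphi|\Lambda^{\frac12+m}r^{-3-m}dx\lesssim M\nu D^2\ep^m=M\ep^{1+m}\Lambda .
\]
This proves the first assertion. By \eqref{speed} and $1/\tau\leq\nu/\Lambda$,
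\[
 |\pa_t(\chi Z)|\lesssim M\frac\nu\Lambda\Lambda^{\frac12+m}r^{-3-m}.
\]
So $(\varphi,\pa_t(\chi Z))=O(M^2\nu\ep^{1+m})$ is negligible.

\emph{Step 2: the time derivatives of the bubbles.} By parity about $\xi_ie_1$,
\[
 (W_t,\chi Z)=\dot q_i^m\int\chi Z^2=\dot q_i^m\big(A_m+O(\ep^{1+2m})\big),
\]
and the error is negligible. For $j\neq i$ we use $|\pa_tW_j|\lesssim MG_j$. If $j\not\succ i$, then \eqref{far} and \eqref{basic} give $|(\pa_tW_j,\chi Z)|\lesssim M\tau\nu\ep^m$. If $j\succ i$, then $m=0$ and
\[
 |(\pa_tW_j,\chi Z)|\lesssim MS_j\Lambda^{-\frac12}\leq M\tau^3\nu .
\]

\emph{Step 3: the nonlinear term.} In $\Omega_i$ we have $|u-\iota_iW|\lesssim MB+E$ and $B\lesssim W$. By \eqref{taylor}, \eqref{far} and $W^{1/3}E^2\leq W^{4/3}E+E^{7/3}$,
\[
 |{\cal E}|\lesssim M^3B^2W^{\frac13}+f'(W)E+E^{\frac73}.
\]
For the first term,
\[
 \int_{\Omega_i}B^2W^{\frac13}|Z|\lesssim B^2\Lambda^{1+m}\int_{\Omega_i}r^{-4-m}dx\lesssim\nu\ep^{2+m}|\log\ep| .
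\]
The other two terms occur only for $m=0$. For $j\succ i$, \eqref{basic} and $\int W_j^{7/3}\sim\Lambda_j^{3/2}$ give
\begin{align*}
 \int\big(f'(W)W_j+W_j^{\frac73}\big)|Z|&\lesssim\Lambda_j^{\frac32}\Lambda^{-\frac52},\\
 \int f'(W)w_j|Z|&\lesssim S_j\Lambda^{-\frac12},\qquad
 \int w_j^{\frac73}|Z|\lesssim S_j^{\frac73}\Lambda^{\frac16}.
\end{align*}
By \eqref{inside} each of these is $O(\tau^3\Lambda^{1/2})$, and $\Lambda^{1/2}\leq\nu$. Thus $({\cal E},\chi Z)$ is negligible.

\emph{Step 4: the field of the other bubbles.} By \eqref{far}, $|\nabla^kh|\lesssim BD^{-k}$ in $\Omega_i$ for $k\leq2$. We expand $h$ at $\xi_ie_1$ and use \eqref{moments} together with $f'(W)|Z|\lesssim\Lambda^{5/2+m}r^{-7-m}$. For $m=1$ the constant term drops out by parity. The result is
\[
 (f'(W)h,\chi Z)=
 \begin{cases}
 \frac32c_\Q\lambda_i^{\frac12}h(\xi_ie_1)+O(\nu\ep)&(m=0),\\[1mm]
 c_\Q\lambda_i^{\frac32}\pa_1h(\xi_ie_1)+O(\nu\ep^2)&(m=1).
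 \end{cases}
\]

\emph{Step 5: the cutoff.} The function $(\Delta+f'(W))(\chi Z)=2\nabla\chi\cdot\nabla Z+Z\Delta\chi$ is supported in $\Sigma_i$, and its $L^1$ norm is $O(\Lambda^{1/2}\ep^m)$. If $|i|\geq1$, then $|\varphi|\lesssim M\tau B$ in $\Sigma_i$ by (B), \eqref{shell} and $B\geq\tau^{-3}$. So the second term on the right of \eqref{id} is negligible. This proves \eqref{law0} and \eqref{law1}.

For $i=0$ we have $h=0$. We write $\varphi=c+(\varphi-c)$ in the same term and use
\[
 \big(c,(\Delta+f'(W))(\chi Z)\big)=c\,(f'(W),\chi Z)=\tfrac32c\,c_\Q\lambda_0^{\frac12}\big(1+O(\ep^2)\big).
\]
Since $\tilde\lambda_0/\lambda_0=1+O(M\tau)$, this gives \eqref{lawroot}.
\end{proof}

For $g\geq1$ let $\tilde\ell_g$ and $\tilde P_g$ be defined by \eqref{defP} with the corrected parameters. We introduce the coordinates
\[
 z_0=\tilde\lambda_0^{\frac12}/\tau-\gamma_0,\qquad \tilde P_g=P^*+z_g^+{\bf e}_++z_g^-{\bf e}_-,\qquad |z_g|=\max_\pm|z_g^\pm| .
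\]

\begin{lem}\label{Lode}
For $1\leq g\leq L$ put $\Gamma_g=\gamma_0\tilde\lambda_{g-1}^{-3/2}\tilde\ell_g^{-1/2}$. Then $\Gamma_g\sim\nu_g/\Lambda_g\geq1/\tau$ and
\begin{align}
 \dot z_g^\pm&=\Gamma_g\big(k_\pm z_g^\pm+O(|z_g|^2+\tau^{\frac12})\big),\label{odez}\\
 \frac{d}{dt}\frac1{\tilde d_g}&=\tilde\lambda_{g-1}^{-3}\big(\gamma_2+O(|z_g|+\tau^{\frac12})\big).\label{oded}
\end{align}
\end{lem}

\begin{proof}
We evaluate $h_i$ at the center of a bubble $i$ of generation $g$. The parent $g-1$ contributes $-\lambda_{g-1}^{-3/2}(1+O(\ep_g^2))$ to $\iota_ih_i$. Every other bubble of an earlier generation contributes $O(B_{g-1})$. Later generations enter only for lateral $i$, and they contribute $O(\Lambda_{g+1}^{3/2}D_g^{-3})$. Both errors are $O(\tau B_g)$.

For the gradient at $d_ge_1$ we use $|\nabla W_j|\lesssim W_j/r_j$. Earlier generations contribute $O(B_g/\Lambda_{g-1})$, and later ones $O(\tau B_g/D_g)$. For the two other members of generation $g$ we use the expansion of $\Q$ at infinity. Altogether,
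\begin{align*}
 (-1)^gh_g(0)&=2\kappa\mu_g^{\frac32}d_g^{-3}-\lambda_{g-1}^{-\frac32}+O(\tau B_g),\\
 (-1)^gh_{g^+}(d_ge_1)&=\kappa\big(\lambda_g^{\frac32}+\tfrac18\mu_g^{\frac32}\big)d_g^{-3}-\lambda_{g-1}^{-\frac32}+O(\tau B_g),\\
 (-1)^g\pa_1h_{g^+}(d_ge_1)&=-3\kappa\big(\lambda_g^{\frac32}+\tfrac1{16}\mu_g^{\frac32}\big)d_g^{-4}+O(\tau B_g/D_g).
\end{align*}
Each corrected parameter differs from the original one by a factor $1+O(M\tau)$. Hence Lemma \ref{Llaw} gives, with $\tilde P_g=(P_1,P_2)$,
\begin{align*}
 \frac{d}{dt}\big(\tilde\lambda_g^{\frac12},\tilde\mu_g^{\frac12}\big)&=\gamma_0\tilde\lambda_{g-1}^{-\frac32}\big(\Phi(\tilde P_g)+O(\tau^{\frac12})\big),\\
 \frac{d}{dt}\frac1{\tilde d_g}&=\tilde\lambda_{g-1}^{-3}\Big(\frac{3\gamma_1}\kappa P_2^3\Big(P_1^3+\frac{P_2^3}{16}\Big)+O(\tau^{\frac12})\Big).
\end{align*}
The second equation is \eqref{oded}.

These equations, and \eqref{lawroot} with $c=0$, also show that $|\frac{d}{dt}\tilde d_g|\lesssim\nu_g\ep_g$ and $|\frac{d}{dt}\tilde\lambda_{g-1}|\lesssim\nu_{g-1}$. Therefore
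\[
 \Big|\frac{d}{dt}\log\tilde\ell_g\Big|\lesssim\frac{\nu_g\ep_g}{D_g}+\frac{\nu_{g-1}}{\Lambda_{g-1}}\lesssim\tau\frac{\nu_g}{\Lambda_g}.
\]
So $\frac{d}{dt}\tilde P_g=\Gamma_g(\Phi(\tilde P_g)+O(\tau^{1/2}))$. Expanding $\Phi$ at $P^*$ gives \eqref{odez}.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{S9}
\subsection{Choice of the initial data}
We collect the unstable coordinates in a vector
\[
 {\bf X}(t;\alpha)=\big(M^{-\frac12}\beta_i,\ T^{-\frac13}z_0,\ T^{-\frac13}z_g^+\big)\in\R^{3L+2},
\]
where $\beta_{g^+}=\beta_{g^-}$ is counted once. We use the maximum norm on $\R^{3L+2}$.

At $t=0$ we have $\beta_i=M^{1/2}\alpha_i+O(1)$ by \eqref{data} and \eqref{intY}. By Lemma \ref{Llaw}, the corrected parameters differ from the original ones by a factor $1+O(MT)$. Hence, for small $T$,
\begin{equation}\label{init}
 |{\bf X}(0;\alpha)-\alpha|\leq\tfrac12,\qquad |z_g^-(0)|\leq\tfrac12T^{\frac13}.
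\end{equation}

If $|{\bf X}(0;\alpha)|\geq1$, put $t_*(\alpha)=0$. Otherwise let $t_*(\alpha)$ be the supremum of all $t<T$ such that $u$ and the parameters exist on $[0,t]$ and satisfy there
\begin{equation}\label{boot}
 {\rm(A)},\qquad{\rm(B)},\qquad |z_g^-|\leq T^{\frac13}\quad(1\leq g\leq L),\qquad |{\bf X}|<1 .
\end{equation}
The last condition contains (C).

\begin{lem}\label{Lexit}
Suppose that $|{\bf X}(0;\alpha)|\leq1$ and $t_*<T$. Then $u$ and the parameters exist beyond $t_*$, and the first three conditions in \eqref{boot} hold with a margin on $[0,t_*]$. Moreover $|{\bf X}(t_*)|=1$, and every component of ${\bf X}$ of modulus one at $t_*$ has a modulus with positive derivative there.
\end{lem}

\begin{proof}
By (A) and (B), $u$ is bounded on $[0,t_*)$, so it extends beyond $t_*$. The parameters extend by Lemma \ref{Lmod}. Lemma \ref{Lout} gives
\[
 |\varphi|\leq K-\tfrac12+\tfrac12Mw\qquad\text{on }[0,t_*],
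\]
which improves (B). If $|z_g^-|=T^{1/3}$ at some time in $[0,t_*]$, then \eqref{odez} shows that $|z_g^-|$ has a negative derivative there. In view of \eqref{init}, this value is never reached.

We improve (A) by induction on $g$. The bound on $z_0$ gives $\tilde\lambda_0/\lambda_0^*=1+O(T^{1/3})$. Suppose that $\tilde\lambda_{g-1}/\lambda_{g-1}^*=1+O(T^{1/3})$. By \eqref{oded},
\[
 \frac{d}{dt}\frac1{\tilde d_g}=\big(1+O(T^{\frac13})\big)\frac{d}{dt}\frac1{d_g^*}.
\]
Since $1/d_g^*$ is increasing and $\tilde d_g(0)/d_g^*(0)=1+O(MT)$, integration gives $\tilde d_g/d_g^*=1+O(T^{1/3})$. The bound on $z_g^\pm$ then gives the same estimate for $\tilde\lambda_g/\lambda_g^*$ and $\tilde\mu_g/\mu_g^*$. Hence all the ratios in (A) are $1+O(T^{1/3})$.

The first three conditions in \eqref{boot} therefore persist for a short time after $t_*$. This forces $|{\bf X}(t_*)|=1$.

If $|\beta_i|=M^{1/2}$, then $\beta_i\dot\beta_i>0$ by Lemma \ref{Lbeta}. If $|z_g^+|=T^{1/3}$, then $z_g^+\dot z_g^+>0$ by \eqref{odez}. Finally $v=-1$ in $\Sigma_0$, so \eqref{improved} and \eqref{shell} give $|\varphi+1|\lesssim MT$ there. By \eqref{lawroot} with $c=-1$,
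\[
 \tau\dot z_0=z_0+\gamma_0+\frac{d}{dt}\tilde\lambda_0^{\frac12}=z_0+O(T^{\frac12}).
\]
So $z_0\dot z_0>0$ if $|z_0|=T^{1/3}$.
\end{proof}

Assume that $t_*(\alpha)<T$ for every $\alpha\in[-2,2]^{3L+2}$. The margins and the transversality in Lemma \ref{Lexit}, together with continuous dependence on $\alpha$, show that $t_*$ is continuous. Thus
\[
 \alpha\mapsto{\bf X}(t_*(\alpha);\alpha)
\]
is a continuous map on the cube which never vanishes. On the boundary of the cube, \eqref{init} gives $t_*=0$, so the map is within $\frac12$ of the identity there. Its Brouwer degree is therefore one, and it must have a zero. This contradiction shows that $t_*(\alpha)=T$ for some $\alpha$.

We fix this $\alpha$. The corresponding solution satisfies \eqref{boot} and \eqref{improved} on $[0,T)$.

\subsection{The limit profile}
We have $\|G_i\|_2\sim\nu_i\leq\tau$. So \eqref{N1} and \eqref{speed} give $\|F\|_2\lesssim\|\varphi\|_2+M\tau$. Also
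\[
 \|\varphi(0)-v\|_{H^1}\lesssim M^{\frac12}\sum_iB_i\Lambda_i^{\frac32}\Big|_{t=0}\lesssim M^{\frac12}T^3 .
\]
Gronwall's inequality gives $\|F(t)\|_2\lesssim1$ on $[0,T)$. By Duhamel's formula and $\|e^{t\Delta}\|_{L^2\to H^1}\lesssim t^{-1/2}$ for $t\leq1$, the function $\varphi(t)$ converges in $H^1$ to a limit $u_*$, and $\|u_*-v\|_{H^1}\lesssim T^{1/2}$. Since $w(x,t)\to0$ for $x\neq0$, \eqref{improved} gives $\|u_*-v\|_\infty\lesssim MT$.

Next, $|F|\lesssim1+M\bar G$. By Lemma \ref{Lbar} and comparison,
\[
 \big|\varphi(t)-e^{(t-t_1)\Delta}\varphi(t_1)\big|\leq CM\big(w(t)+T-t_1\big)\qquad(t_1<t<T).
\]
Letting $t\to T$ gives $\|u_*-e^{(T-t_1)\Delta}\varphi(t_1)\|_\infty\leq CM(T-t_1)$. So $u_*$ is a uniform limit of continuous functions, and it is continuous. Combining the last two bounds, and letting first $t\to T$ and then $t_1\to T$, we obtain
\begin{equation}\label{unif}
 \lim_{t\to T}\ \sup_x\big(|\varphi(x,t)-u_*(x)|-CMw(x,t)\big)_+=0 .
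\end{equation}
If $T$ is chosen small depending on $\delta$, assertion (i) follows. In particular $u_*(0)<0$.

\subsection{Blowup rates}
By \eqref{unif} and \eqref{shell}, $\sup_{\Sigma_0}|\varphi-u_*(0)|\to0$ as $t\to T$. Then \eqref{lawroot} gives $\frac{d}{dt}\tilde\lambda_0^{1/2}\to\gamma_0u_*(0)$. Since $\tilde\lambda_0\to0$, we get $\lambda_0\simeq\gamma_0^2u_*(0)^2\tau^2$.

Let $\bar z=\limsup_{t\to T}|z_g|\leq T^{1/3}$. In the time variable $\int\Gamma_g\,dt$, which tends to infinity, \eqref{odez} is a hyperbolic linear system with a forcing term of size $O(|z_g|^2+\tau^{1/2})$. We integrate the equation for $z_g^-$ forward, and the equation for the bounded function $z_g^+$ backward from infinity. This gives $\bar z\lesssim\bar z^2$, and so $\bar z=0$. Thus $\tilde P_g\to P^*$, which yields the formulas for $\lambda_g$ and $\mu_g$ in (ii).

Suppose inductively that $\lambda_{g-1}$ is asymptotic to a positive multiple of $\tau^{a_{g-1}}$. Integration of \eqref{oded} gives
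\[
 \frac1{d_g}\simeq\frac{\gamma_2\,\tau}{(3a_{g-1}-1)\lambda_{g-1}^3}.
\]
Hence $\lambda_g$ and $\mu_g$ are asymptotic to positive multiples of $\tau^{5a_{g-1}-2}=\tau^{a_g}$. This proves (ii).

By (A) and (B), $u$ is bounded on $\{|x|\geq r\}\times[0,T)$ for every $r>0$. Finally, $\varphi$ and the bubbles of the generations before $L$ are $O(MB_L)$. At each point, all but the largest bubble of generation $L$ are $O(B_L)$. Since $MB_L=o(\Lambda_L^{-3/2})$ and $\mu_L<\lambda_L$ for $t$ near $T$, we conclude that $\|u(t)\|_\infty\simeq\mu_L^{-3/2}$. This proves (iii) and completes the proof of Theorem \ref{Thm1}. \qed

\begin{thebibliography}{99}
\bibitem{Ar1} S. Aryan, Soliton resolution for the energy-critical nonlinear heat equation in the radial case, arXiv:2405.06005.
\bibitem{Ar2} S. Aryan, Continuous-in-time bubbling for the energy-critical heat flow, arXiv:2512.18840.
\bibitem{BK} J. Bricmont, A. Kupiainen, Universality in blow-up for nonlinear heat equations, Nonlinearity 7 (1994).
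\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller--Segel system, arXiv:2409.05363.
\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017).
\bibitem{CdPM} C. Cort\'azar, M. del Pino, M. Musso, Green's function and infinite-time bubbling in the critical nonlinear heat equation, J. Eur. Math. Soc. 22 (2020).
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DdPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, Large energy entire solutions for the Yamabe equation, J. Differential Equations 251 (2011).
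\bibitem{dPMW5} M. del Pino, M. Musso, J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, Acta Math. Sin. (Engl. Ser.) 35 (2019).
\bibitem{dPMWt} M. del Pino, M. Musso, J. Wei, Existence and stability of infinite time bubble towers in the energy critical heat equation, Anal. PDE 14 (2021).
\bibitem{dPMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{DM} T. Duyckaerts, F. Merle, Dynamics of threshold solutions for energy-critical wave equation, Int. Math. Res. Pap. (2008).
\bibitem{FHV} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000).
\bibitem{GK} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987).
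\bibitem{GMS} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004).
\bibitem{Ha5} J. Harada, A higher speed type II blowup for the five dimensional energy critical heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).
\bibitem{Ha6} J. Harada, A type II blowup for the six dimensional energy critical heat equation, Ann. PDE 6 (2020), arXiv:2002.00528.
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994).
\bibitem{Hout} R. van der Hout, On the nonexistence of finite time bubble trees in symmetric harmonic map heat flows from the disk to the 2-sphere, J. Differential Equations 192 (2003).
\bibitem{JK} J. Jendrej, J. Krieger, Concentric bubbles concentrating in finite time for the energy critical wave maps equation, preprint (2025).
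\bibitem{KM1} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, Comm. Pure Appl. Math. 78 (2025).
\bibitem{KM2} K. Kim, F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation, arXiv:2601.12517.
\bibitem{Kim} T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.
\bibitem{MR} Y. Martel, P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical NLS, arXiv:1512.00900.
\bibitem{MM} H. Matano, F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Rey} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, J. Funct. Anal. 89 (1990).
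\bibitem{Sch} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012).
\bibitem{Top} P. Topping, An example of a nontrivial bubble tree in the harmonic map heat flow, in: Harmonic Morphisms, Harmonic Maps, and Related Topics, Chapman \& Hall/CRC (2000).
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.
\end{thebibliography}

\end{document}
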